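\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\IA{\mathbf A}
\def\IC{\mathbf C}
\def\IP{\mathbf P}
\def\IQ{\mathbf Q}
\def\IR{\mathbf R}
\def\IZ{\mathbf Z}
\def\vx{{\bf x}}
\def\vy{{\bf y}}
\def\eps{\varepsilon}
\def\cC{\mathcal C}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}
\title{Integers represented by decomposable forms of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11D57; 11D45 Secondary 11E76; 14G05; 14T90}
\keywords{Decomposable forms, norm forms, represented integers, determinant method}

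\begin{abstract}
Let $F$ be a decomposable form of degree $d$ in $n$ variables, with integer coefficients and with linear factors in general position. For $d>2^{2n-1}$ we prove that the number of integers of absolute value at most $Z$ represented by $F$ is asymptotic to $C_FZ^{n/d}$, with an explicit constant $C_F$ and a power saving in the error term. In this range of degrees, this extends the theorem of Stewart and Xiao from binary forms to any number of variables. It applies in particular to incomplete norm forms. The main step is to show that almost all solutions of $F(\vx)=F(\vy)\neq 0$ come from automorphisms of $F$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Let $n\geq 2$, and let $F\in\IZ[x_1,\ldots,x_n]$ be a decomposable form of degree $d$, so that
$$F=L_1\cdots L_d$$
with non-zero linear forms $L_i$ having algebraic coefficients. We write $R_F(Z)$ for the number of integers $h$ with $0<|h|\leq Z$ such that $F(\vx)=h$ is soluble in $\vx\in\IZ^n$. For irreducible binary forms of degree $d\geq 3$, Erd\H{o}s and Mahler \cite{EM} proved that $R_F(Z)\gg Z^{2/d}$. After work of Hooley \cite{Hooley}, Heath-Brown \cite{HB} and many others, Stewart and Xiao \cite{SX} obtained an asymptotic formula for every binary form of degree $d\geq3$ and non-zero discriminant. This article deals with the same problem in more variables.

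For $1\leq f\leq n-1$ let $m_f$ be the largest number of indices $i$ for which $L_i$ vanishes identically on one and the same $f$-dimensional subspace of $\IC^n$. Put $m=m_1$. Our standing assumption is
\begin{equation}\label{hyp}
\kappa:=\max_{1\leq f\leq n-1}\left(\frac{m_f}{d}\right)^{1/(n+f)}<\frac12 .
\end{equation}
It implies that $nm/d<1/4$, and so
$$\delta=(1-2\kappa)\left(1-\frac{nm}{d}\right)$$
is positive. Let $V_F$ be the volume of $\{\vx\in\IR^n;\ |F(\vx)|\leq1\}$, and put
$$\Aut F=\{A\in\GL_n(\IQ);\ F\circ A=F\},\qquad \nu(\vx)=|\{A\in\Aut F;\ A\vx\in\IZ^n\}|.$$
We shall see that $V_F$ and $\Aut F$ are finite. Hence $\nu$ is a periodic function on $\IZ^n$, and the mean value $W_F$ of $1/\nu$ is a positive rational number. If $\Aut F\subset\GL_n(\IZ)$ then $W_F=1/|\Aut F|$.

\begin{theorem}\label{main}
Suppose that (\ref{hyp}) holds, and let $\eps>0$. Then for $Z\geq 1$ we have
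$$R_F(Z)=W_FV_FZ^{n/d}+O_{F,\eps}\left(Z^{(n-\delta)/d+\eps}\right).$$
For all but $O_{F,\eps}(Z^{(n-\delta)/d+\eps})$ of the integers counted by $R_F(Z)$, the representations lie in a single orbit of $\Aut F$.
\end{theorem}

We say that the factors of $F$ are in general position if any $n$ of them are linearly independent.

\begin{corollary}\label{corgp}
Suppose that the factors of $F$ are in general position and that $d>2^{2n-1}$. Then Theorem \ref{main} applies, with $m=n-1$ and $\kappa=d^{-1/(2n-1)}$. In particular, it applies to
\begin{equation}\label{powerform}
F(\vx)=N_{K/\IQ}(x_1+\theta x_2+\cdots+\theta^{n-1}x_n),\qquad K=\IQ(\theta),
\end{equation}
for every algebraic integer $\theta$ of degree $d>2^{2n-1}$. If here $K$ has no non-trivial automorphism, then $W_F=1$ for odd $d$ and $W_F=1/2$ for even $d$.
\end{corollary}

For ternary forms the condition reads $d\geq 33$. Over a field without intermediate fields, for instance one of prime degree, general position is not needed.

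\begin{corollary}\label{corprim}
There is a number $d_0(n)$ with the following property. Let $K$ be a number field of degree $d\geq d_0(n)$ whose only subfields are $\IQ$ and $K$, and let $\omega_1,\ldots,\omega_n$ be integers of $K$ that are linearly independent over $\IQ$. Then Theorem \ref{main} applies to $N_{K/\IQ}(\omega_1x_1+\cdots+\omega_nx_n)$.
\end{corollary}

The number of \emph{solutions} of $0<|F(\vx)|\leq Z$ is well understood. Ramachandra \cite{Ram} found its asymptotics for the forms (\ref{powerform}) with $d\geq 8n^6$, and Thunder \cite{Thunder} did so for all forms of finite type. Thunder's theorem was extended by Liu \cite{Liu} to the $p$-adic setting, and by Stewart \cite{Stewart} to forms that may have rational zeros. To pass from solutions to values one has to know how often two solutions give the same value, and we know of no earlier asymptotic formula for $R_F(Z)$ with $F$ irreducible and $d>n\geq3$. The missing information is supplied by the next theorem. We write $|\cdot|$ for the maximum norm of a vector.

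\begin{theorem}\label{paucity}
Suppose that (\ref{hyp}) holds. Then $\Aut F$ is finite. For $B\geq1$ the number of pairs $\vx,\vy\in\IZ^n$ with
$$F(\vx)=F(\vy)\neq0,\qquad |\vx|,|\vy|\leq B,\qquad \vy\neq A\vx\ \text{ for all }A\in\Aut F$$
is $O_{F,\eps}(B^{n-1+2\kappa+\eps})$.
\end{theorem}

For factors in general position the exponent $n-1+2\kappa$ tends to $n-1$ as $d$ grows, and this limit cannot be lowered. Indeed, take in (\ref{powerform}) a unit $\theta$ of norm $1$ such that $K$ has no non-trivial automorphism. Then every pair $\vx=(x_1,\ldots,x_{n-1},0)$, $\vy=(0,x_1,\ldots,x_{n-1})$ with $0<|\vx|\leq B$ is counted.

The closest earlier result in many variables is due to Salberger and Wooley \cite{SW}. They used the determinant method to prove the paucity of non-diagonal solutions for the form $x_1^d+\cdots+x_n^d$ when $d\geq(2n)^{4n}$. We also rely on the determinant method, which goes back to Bombieri and Pila \cite{BP} and, in its $p$-adic version, to Heath-Brown \cite{HB} and Broberg \cite{Broberg}. Section \ref{congr} bounds the number of integer points away from subvarieties of small degree. Such subvarieties can move in large families on the hypersurface $F(\vx)=F(\vy)$, and Sections \ref{proj} and \ref{fam} limit the size of these families. The passage from Theorem \ref{paucity} to Theorem \ref{main} follows the plan used for binary forms in \cite{HB,SX}.

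The method needs the degree to be large. For $n\geq 3$ and factors in general position, we leave the range $n<d\leq 2^{2n-1}$ open. The implied constant in Theorem \ref{main} is ineffective because of Lemma \ref{schmidt}.

\section{Prerequisites}\label{prereq}
Algebraic sets are taken over $\IC$ unless another field is named, and a variety is an irreducible algebraic set. The degree of an algebraic set is the sum of the degrees of its components, so that $\deg(Y\cap Y')\leq\deg Y\cdot\deg Y'$. For $Y\subset\IA^N$ we put
$$Y(B)=\{P\in Y\cap\IZ^N;\ |P|\leq B\}.$$
We often use the elementary bound
\begin{equation}\label{trivial}
|Y(B)|\ll_{N,\deg Y}B^{\dim Y}\qquad(B\geq1).
\end{equation}
The varieties of degree at most $\Delta$ in $\IP^N$ have only finitely many Hilbert functions, and they are defined, as schemes, by forms of degree $O_{N,\Delta}(1)$; see \cite[Section 1]{Sal07}. In particular, their singular loci have degree $O_{N,\Delta}(1)$.

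By a cone we mean an affine variety that is stable under scalar multiplication. We identify cones of dimension $k+1$ with projective varieties of dimension $k$.

\begin{lemma}\label{dimgrowth}
If $Y\subset\IA^N$ is a cone of dimension $n\geq2$ that is not a linear space defined over $\IQ$, then $|Y(B)|\ll_{Y,\eps}B^{n-1+\eps}$.
\end{lemma}
\begin{proof}
If the integer points are not Zariski dense in $Y$ we use (\ref{trivial}). Otherwise $Y$ is defined over $\IQ$ and has degree at least $2$. By Salberger's dimension growth theorem \cite[Theorem 0.1]{Sal23}, a projective variety over $\IQ$ of dimension $n-1$ and degree at least $2$ has $O(B^{n-1+\eps})$ rational points of height at most $B$. Summing over the greatest common divisor of the coordinates gives the claim.
\end{proof}

\begin{lemma}[Schmidt \cite{Schmidt}]\label{schmidt}
Let $L$ be a linear form in $n$ variables with algebraic coefficients. Then $|L(\vx)|\gg_{L,\eps}|\vx|^{1-n-\eps}$ for all $\vx\in\IZ^n$ with $L(\vx)\neq0$.
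\end{lemma}
Schmidt states this for real coefficients that are linearly independent over $\IQ$. The general case follows on taking real and imaginary parts and expressing the coefficients in a basis of their $\IQ$-span.

Let $\Omega$ be the algebraically closed field of Puiseux series over $\IC$, and let $v:\Omega^\times\to\IQ$ be its valuation. We need the following part of the structure theorem of tropical geometry, which originates in the work of Bieri and Groves \cite{BG}; see \cite[Theorems 3.2.3 and 3.3.5]{MS}.

\begin{lemma}\label{trop}
Let $Y$ be a closed subvariety of dimension $u$ of the torus $(\Omega^\times)^N$. Then the closure in $\IR^N$ of $\{(v(z_1),\ldots,v(z_N));\ (z_1,\ldots,z_N)\in Y\}$ is connected, and it is a finite union of convex polyhedra of dimension $u$.
\end{lemma}

Finally we recall some properties of Chow varieties; see \cite[Section I.3]{Kollar}. The non-zero effective $k$-cycles of bounded degree in $\IP^N$ are parametrised by a projective algebraic set $\Ch$, in which the varieties form a constructible subset. We use the same letter for a cycle and for its support. The conditions $P\in\Gamma$ and $\Gamma\subset\Gamma'$ are closed. If $T$ is a smooth irreducible curve and $t\mapsto\Gamma_t$ is a morphism $T\to\Ch$, then every component of the total space $\{(t,P);\ P\in\Gamma_t\}$ has dimension $k+1$ and dominates $T$.

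\begin{lemma}\label{limit}
Let $\Phi$ be a variety and $\phi\mapsto\Gamma_\phi$ a morphism $\Phi\to\Ch$. Let $H\subset\IP^N$ be a hyperplane and $G\subset\IP^N$ an algebraic set. Suppose that $\Gamma_\phi\cap H\subset G$ for all $\phi$ in a dense open set $U\subset\Phi$. Then for every $\phi_0\in\Phi$ and every $P\in(\Gamma_{\phi_0}\cap H)\setminus G$, some component of $\Gamma_{\phi_0}$ through $P$ is contained in $H$.
\end{lemma}
\begin{proof}
Choose a smooth irreducible curve $T$, a point $0\in T$, and a morphism $T\to\Phi$ that sends $0$ to $\phi_0$ and all other points into $U$. The intersection of the total space with $T\times H$ has a component $D$ through $(0,P)$ of dimension at least $k$. The non-empty open subset $D\setminus(T\times G)$ of $D$ lies over $0$. Hence $D$ lies over $0$, and it is a component of $\Gamma_{\phi_0}$.
\end{proof}

\section{Combining congruences}\label{congr}
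The form $F$ plays no role in this section, and $\kappa$ may be any number in $(0,1)$.

\begin{proposition}\label{count}
Let $0\leq u\leq r$ be integers, and let $V\subset\IA^N$ be an algebraic set of dimension at most $r$. Let $S(B)$ be the set of $P\in V(B)$ such that, for every $k>u$, all $k$-dimensional subvarieties of $V$ through $P$ have degree at least $\kappa^{-k}$. Then
$$|S(B)|\ll_{V,r,\kappa,\eps}B^{u+(r-u)\kappa+\eps}.$$
\end{proposition}

A direct iteration of the determinant method would need a new modulus of size about $B^\kappa$ for each drop in dimension. We shall make one modulus of this size serve for all of them. The idea of changing a squarefree modulus one prime at a time, and comparing the resulting auxiliary varieties, is due to Salberger \cite{Sal23}. We combine it with Ramsey's theorem.

Fix $\eta>0$ with $\kappa+(r+2)\eta<1$. We assume that $B$ is sufficiently large in terms of all the parameters. The first lemma is a version of the basic step of the $p$-adic determinant method \cite{HB,Broberg,Sal07}.

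\begin{lemma}\label{det}
Given $\Delta$, there are numbers $b$ and $\Delta_1$, depending only on $N,\Delta,\kappa,\eta$, with the following property. Let $Y\subset\IA^N$ be a variety of dimension $k\geq1$ and degree $e$, where $\kappa^{-k}\leq e\leq\Delta$. Then there are an algebraic set $Y^*\subsetneq Y$ of degree at most $\Delta_1$ and, for each $P\in Y(B)\setminus Y^*$, an integer $\rho$ with $0<|\rho|\leq B^b$, such that the following holds. If $q\geq B^{\kappa+\eta}$ is squarefree and coprime to $\rho$, then
$$\{P'\in Y(B);\ P'\equiv P \bmod q\}$$
is contained in a proper algebraic subset of $Y$ of degree at most $\Delta_1$.
\end{lemma}
\begin{proof}
The ideal of $Y$ is generated by polynomials of degree at most $D_0=D_0(N,\Delta)$. Consider the space of polynomials of degree at most $D_0$ that vanish on $Y(B)$. If one of them does not vanish on $Y$, we let $Y^*$ be its zero set in $Y$, and we are done. Otherwise this space generates the ideal of $Y$, and by Cramer's rule it has a basis of integer polynomials with coefficients of size $B^{O(1)}$. In this case let $Y^*$ be the singular locus of $Y$. For $P\in Y(B)\setminus Y^*$, the Jacobian matrix of the basis at $P$ has a non-zero minor $\rho$ of order $N-k$, and $|\rho|\leq B^b$ for a suitable $b$. We may assume that this minor belongs to the last $N-k$ variables.

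Let $h(t)$ be the dimension of the space of polynomials of degree at most $t$ modulo the ideal of $Y$. Then $h(t)=et^k/k!+O_{N,\Delta}(t^{k-1})$. Let $D$ be a large integer and $h=h(D)$. Choose monomials $M_1,\ldots,M_h$ of degree at most $D$ such that, for each $t\leq D$, those of degree at most $t$ form a basis of that space. Then
$$\sum_{i=1}^h\deg M_i=Dh-\sum_{t<D}h(t)=\left(\frac{k}{k+1}+o(1)\right)Dh.$$
Here and below, $o(1)$ refers to $D\to\infty$ and is uniform in $Y$.

Let $P_1,\ldots,P_h\in Y(B)$ be congruent to $P$ modulo $q$, and let $p$ be a prime factor of $q$. Since $p\nmid\rho$, the $p$-adic implicit function theorem gives power series $\psi_i\in\IZ_p[[z_1,\ldots,z_k]]$ with $M_i(P_j)=\psi_i({\bf z}_j)$, where ${\bf z}_j\in p\IZ^k$ consists of the first $k$ coordinates of $P_j-P$. Expanding by multilinearity, we see that $\det(M_i(P_j))$ is divisible by $p^\lambda$, where $\lambda$ is the least possible sum of the degrees of $h$ distinct monomials in $k$ variables. We have
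$$\lambda=\left(\frac{k}{k+1}+o(1)\right)(k!\,h)^{1/k}h=\left(\frac{k}{k+1}+o(1)\right)e^{1/k}Dh.$$
As $(\kappa+\eta)e^{1/k}\geq1+\eta/\kappa$, we can fix $D=D(N,\Delta,\kappa,\eta)$ so that $(\kappa+\eta)\lambda\geq1+\sum\deg M_i$. The determinant is a multiple of $q^\lambda$ of absolute value at most $h!\,B^{\sum\deg M_i}$, so it vanishes when $B>h!$. This holds for every choice of the $P_j$. Hence some non-trivial linear combination of the $M_i$ vanishes at all $P'\in Y(B)$ with $P'\equiv P\bmod q$. It does not vanish on $Y$, and its degree is at most $D$.
\end{proof}

Let $\cP$ be a set of primes in $[B^\eta,2B^\eta]$. For $I\subset\cP$ let $q_I$ be the product of the primes in $I$. Put $s_0=\lceil\kappa/\eta\rceil+1$, so that $q_I\geq B^{\kappa+\eta}$ whenever $|I|\geq s_0$. For $S\subset S(B)$ we say that $(S,\cP)$ is \emph{$(k,s,\Delta)$-covered} if, for every $s$-element set $I\subset\cP$ and every class $c\in(\IZ/q_I\IZ)^N$, the points of $S$ in $c$ lie on an algebraic set $V(I,c)\subset V$ of dimension at most $k$ and degree at most $\Delta$.

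\begin{lemma}\label{step}
Let $k>u$, $s\geq s_0$ and $\Delta$ be given. There is a number $\Delta'$, and for each $M'$ a number $M$, both independent of $B$, such that the following holds. If $(S,\cP)$ is $(k,s,\Delta)$-covered and $|\cP|=M$, then $S$ is a union of sets $S_{\cP'}$, indexed by the $M'$-element subsets $\cP'$ of $\cP$, such that each $(S_{\cP'},\cP')$ is $(k-1,s+1,\Delta')$-covered.
\end{lemma}
\begin{proof}
Take $b$ and $\Delta_1$ from Lemma \ref{det}, and fix a set $Y^*$ for each variety $Y$ to which that lemma applies. Let $J\subset\cP$ have $s+1$ elements, and let $c$ be a class modulo $q_J$. Consider all components of the sets $V(I,c\bmod q_I)$ with $I\subset J$ and $|I|=s$. Let $V'(J,c)$ be the union of the following sets:
\begin{itemize}
\item[(a)] the components of dimension less than $k$;
\item[(b)] the intersections of two distinct components of dimension $k$;
\item[(c)] the sets $Y^*$, for the components $Y$ of dimension $k$ and degree at least $\kappa^{-k}$;
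\item[(d)] for each $Y$ as in (c), one proper algebraic subset of $Y$ of degree at most $\Delta_1$ that contains $Y(B)\cap c$, if such a subset exists.
\end{itemize}
Then $\dim V'(J,c)\leq k-1$, and $\deg V'(J,c)\leq\Delta'$ for a number $\Delta'$ depending only on $s,\Delta,\Delta_1$. We say that $J$ \emph{catches} $P$ if $P\in V'(J,P\bmod q_J)$. Let $S_{\cP'}$ be the set of points of $S$ that are caught by all $(s+1)$-element subsets of $\cP'$. It remains to show that each $P\in S$ lies in one of these sets.

Colour the $(s+1)$-element subsets of $\cP$ according to whether or not they catch $P$. If $M$ is large enough, Ramsey's theorem gives a set $\cP''\subset\cP$ of at least $\max\{M',s+1+b/\eta\}$ primes whose $(s+1)$-element subsets all have the same colour. If they catch $P$ we are done. Suppose that none of them does.

For each $s$-element set $I\subset\cP''$ choose a component $Y_I$ of $V(I,P\bmod q_I)$ through $P$. By (a) it has dimension $k$. By (b) we have $Y_I=Y_{I'}$ whenever $|I\cup I'|=s+1$. Exchanging one prime at a time, we find that all the $Y_I$ are equal to one variety $Y$. Since $P\in S(B)$ and $k>u$, we have $\deg Y\geq\kappa^{-k}$, and (c) shows that $P\notin Y^*$. At most $b/\eta$ primes of $\cP''$ divide the integer $\rho$ that Lemma \ref{det} attaches to $Y$ and $P$. So there is an $(s+1)$-element set $J\subset\cP''$ with $q_J$ coprime to $\rho$. By Lemma \ref{det} and (d), this $J$ catches $P$, which is a contradiction.
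\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
For any $\cP$ the pair $(S(B),\cP)$ is $(r,s_0,\deg V)$-covered, with $V(I,c)=V$. We apply Lemma \ref{step} with $k=r,r-1,\ldots,u+1$. Since $\Delta'$ does not depend on $M'$, we can first determine all the degree bounds. We then determine the sizes of the sets of primes in reverse order, the last size being $s=s_0+r-u$. For large $B$ the interval $[B^\eta,2B^\eta]$ contains enough primes to start.

It follows that $S(B)$ is a union of $O(1)$ sets $S$ of the following kind. There is a product $q\ll B^{\kappa+(r+2)\eta}$ of $s$ distinct primes such that the points of $S$ in any class modulo $q$ lie on an algebraic set of dimension at most $u$ and degree $O(1)$. By (\ref{trivial}), applied after an affine change of variables, each class contains $O((B/q)^u)$ points of $S$. The Zariski closure of $V\cap\IZ^N$ is a fixed algebraic set over $\IQ$ of dimension at most $r$, so its integer points occupy $O(p^r)$ classes modulo any prime $p$. Thus $S$ meets $O(q^r)$ classes modulo $q$, and $|S|\ll B^uq^{r-u}$. Taking $\eta$ small completes the proof.
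\end{proof}

\section{Comparing the two projections}\label{proj}
We return to the form $F$ and to the number $\kappa$ in (\ref{hyp}). Put
$$X=\{(\vx,\vy)\in\IA^{2n};\ F(\vx)=F(\vy)\}.$$
For $Y\subset\IA^{2n}$ we write $Y^\circ$ for the part of $Y$ where $F(\vx)\neq0$. We first show that a subvariety of small degree that meets $X^\circ$ has dimension at most $n$.

\begin{lemma}\label{degree}
Let $1\leq f\leq n-1$, and let $Y\subset X$ be a variety of dimension $n+f$ with $Y^\circ\neq\emptyset$. Then $\deg Y\geq d/m_f$.
\end{lemma}
\begin{proof}
Take $(\vx_0,\vy_0)\in Y^\circ$. Intersecting $Y$ with the space $\vx=\vx_0$, and with further hyperplanes if necessary, we obtain a variety $V\subset\IA^n$ of dimension $f$ and degree at most $\deg Y$ on which $F$ is a non-zero constant. The closure of $V$ in $\IP^n$ meets the hyperplane at infinity in a set $V_\infty$ of pure dimension $f-1$. Each component of $V_\infty$ spans a subspace of $\IC^n$ of dimension at least $f$, so at most $m_f$ of the $L_i$ vanish on it identically.

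A general linear section of codimension $f-1$ therefore yields a projective curve in the closure of $V$ that has at most $\deg V$ points at infinity, at each of which at most $m_f$ of the $L_i$ vanish. Every hyperplane $L_i=0$ meets this curve, and it can do so only at infinity. Hence $d\leq m_f\deg V$.
\end{proof}

We call a cone $Y\subset\IA^{2n}$, over $\IC$ or over $\Omega$, \emph{small} if
$$\deg Y<\frac{d}{2m},\qquad Y^\circ\neq\emptyset,\qquad F(\vy)=cF(\vx)\ \text{ on $Y$ for some constant }c\neq0 .$$
The constant $c$ is allowed so that the maps $(\vx,\vy)\mapsto(\vx,\tau\vy)$, $\tau\neq0$, preserve smallness. For a non-zero $\vx\in\Omega^n$ let $v(\vx)$ be the least valuation of a coordinate. The next lemma says that $\vx$ and $\vy$ have proportional sizes along a small cone.

\begin{lemma}\label{constant}
If $Y$ is a small cone over $\Omega$, then $v(\vy)-v(\vx)$ is constant on $Y^\circ$.
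\end{lemma}
\begin{proof}
Let $u=\dim Y$ and $e=\deg Y$. As $m<d$, the linear map
$$(\vx,\vy)\mapsto(L_1(\vx),\ldots,L_d(\vx),L_1(\vy),\ldots,L_d(\vy))$$
is injective. It sends $Y^\circ$ onto a closed subvariety of $(\Omega^\times)^{2d}$. Let $\cT\subset\IR^{2d}$ be the set attached to this subvariety in Lemma \ref{trop}. Denote the coordinate functions on $\IR^{2d}$ by $a_1,\ldots,a_d,b_1,\ldots,b_d$, and put $a=\min a_i$ and $b=\min b_j$.

We have $v(L_i(\vx))\geq v(\vx)$, with strict inequality only if $L_i$ vanishes at the leading coefficient of $\vx$, which is a non-zero vector in $\IC^n$. This happens for at most $m$ indices $i$, and the same holds for $\vy$. So it suffices to show that $b-a$ is constant on $\cT$. Moreover, after a subdivision, $\cT$ is a finite union of $u$-dimensional polyhedra $\sigma$, each equipped with sets $I$ and $J$ of at least $d-m$ indices such that
$$a_i=a\quad(i\in I),\qquad b_j=b\quad(j\in J)\qquad\text{on }\sigma.$$
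Since $\cT$ is connected, we need only show that $b-a$ is constant on each $\sigma$.

Suppose that it is not constant on $\sigma$. Let $\Sigma$ be the $u$-dimensional linear space parallel to $\sigma$. As $Y$ is a cone, $\cT$ is invariant under translation along $(1,\ldots,1)$, so this vector lies in $\Sigma$. Fix $i_0\in I$ and $j_0\in J$. The functions $z_1=b_{j_0}$ and $z_2=a_{i_0}$ are distinct on $\Sigma$ and both equal $1$ at $(1,\ldots,1)$. Hence they are linearly independent on $\Sigma$. Choose further coordinate functions so that $z_1,\ldots,z_u$ form a basis of the dual of $\Sigma$. Let $w\in\Sigma$ be given by $z_1(w)=1$ and $z_2(w)=\cdots=z_u(w)=0$. We claim that every coordinate function $z_0$ satisfies
\begin{equation}\label{slopes}
|z_0(w)|\leq e\qquad\text{and}\qquad|z_0(w)-1|\leq e.
\end{equation}

This is clear if $z_0$ is among $z_1,\ldots,z_u$. Otherwise, project $Y$ to $\IA^{u+1}$ by the linear forms that correspond to $z_0,\ldots,z_u$. The image satisfies a non-trivial polynomial equation of degree at most $e$. At each point of $Y^\circ$, two terms of this equation have the same valuation. So $\cT$ lies in a finite union of hyperplanes
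$$\sum_{l=0}^u(\alpha_l-\beta_l)z_l=\text{constant},$$
where $\alpha\neq\beta$ are the exponent vectors of two monomials of degree at most $e$. The convex set $\sigma$ lies in one of these hyperplanes. For this one $\alpha_0\neq\beta_0$, because $z_1,\ldots,z_u$ are independent on $\Sigma$. Evaluating the linear part at $w$ gives
$$(\alpha_0-\beta_0)z_0(w)=\beta_1-\alpha_1,\qquad(\alpha_0-\beta_0)(z_0(w)-1)=(\beta_0+\beta_1)-(\alpha_0+\alpha_1).$$
Both right-hand sides have absolute value at most $e$, and (\ref{slopes}) follows.

Now $\sum b_j-\sum a_i=v(c)$ on $\cT$, so $\sum b_j(w)=\sum a_i(w)$. Also $a_i(w)=0$ for $i\in I$, and $b_j(w)=1$ for $j\in J$. By (\ref{slopes}) we get
$$d=\sum_{i\notin I}a_i(w)-\sum_{j\notin J}(b_j(w)-1)\leq2me,$$
which contradicts the smallness of $Y$.
\end{proof}

\section{Bounding the families of small cones}\label{fam}
Fix $k$ with $1\leq k\leq n-1$. Let $\Ch$ be the Chow variety of $k$-cycles of degree less than $d/(2m)$ in $\IP^{2n-1}$. The small cones of dimension $k+1$ over $\IC$ form a constructible subset of $\Ch$. Let $\cC$ be its closure, and let $H_j\subset\IP^{2n-1}$ be the hyperplane $L_j(\vy)=0$. A member of $\cC$ need not satisfy an equation $F(\vy)=cF(\vx)$ with $c\neq0$, but two consequences of such an equation survive.

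\begin{lemma}\label{closure}
Let $\Gamma\in\cC$.
\begin{itemize}
\item[(i)] If $\Gamma$ has a point with $\vx\neq0$ and $\vy\neq0$, then all its points have this property.
\item[(ii)] If no component of $\Gamma$ lies in $H_j$, then $F(\vx)=0$ on $\Gamma\cap H_j$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose a smooth irreducible curve $T$, a point $0\in T$, and a morphism $t\mapsto\Gamma_t$ from $T$ to $\cC$ such that $\Gamma_0=\Gamma$ and $\Gamma_t$ is small for $t\neq0$. On a small cone, $L_j(\vy)=0$ implies $F(\vx)=0$. So (ii) follows from Lemma \ref{limit}.

For (i), embed $\IC(T)$ in $\Omega$ by means of a local parameter at $0$. The total space of the family is irreducible, and its generic fibre gives a small cone $Y$ over $\Omega$. Let $P\in\Gamma$. Through $(0,P)$ there passes an irreducible curve in the total space that lies neither over $0$ nor in the set $F(\vx)=0$. A branch of this curve gives a point $(\vx,\vy)$ of $Y^\circ$ whose reduction in $\IP^{2n-1}(\IC)$ is $P$. Both halves of $P$ are non-zero if and only if $v(\vx)=v(\vy)$. By Lemma \ref{constant}, this condition does not depend on $P$.
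\end{proof}

Fix $\vx_0\in\IC^n$ with $F(\vx_0)\neq0$. For a linear subspace $\Lambda\subset\IC^n$, let $\Psi_\Lambda$ be the set of triples
$$(\Gamma',\Gamma,\vy)\in\cC\times\Ch\times(\IC^n\setminus\{0\})\quad\text{with}\quad(\vx_0:\vy)\in\Gamma\subset\Gamma'\cap\IP(\IC^n\oplus\Lambda).$$
This set is closed. Since $\cC\times\Ch$ is projective, the image $S_\Lambda$ of $\Psi_\Lambda$ in $\IC^n\setminus\{0\}$ is closed as well. It is stable under multiplication by non-zero scalars, and hence so are its components.

\begin{lemma}\label{induction}
If $S_\Lambda$ is not empty, then $\dim S_\Lambda\leq\dim\Lambda-k$.
\end{lemma}
\begin{proof}
Let $(\Gamma',\Gamma,\vy)\in\Psi_\Lambda$. By Lemma \ref{closure}(i), the cycle $\Gamma'$ has no point with $\vy=0$. So the linear projection $(\vx:\vy)\mapsto\vy$ is a finite morphism from $\Gamma$ to $\IP(\Lambda)$, and $\dim\Lambda\geq k+1$. This proves the lemma when $\dim S_\Lambda=1$.

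We continue by induction on $\dim\Lambda$, and we assume that $g=\dim S_\Lambda\geq2$. Let $S$ be a component of $S_\Lambda$ of dimension $g$, and let $\Phi$ be a component of $\Psi_\Lambda$ that maps onto $S$. Pick a point of $\Phi$. Its cycle $\Gamma'$ has fewer than $d/(2m)$ components. None of them lies in the space $\vy=0$, so each lies in at most $m$ of the $H_j$. Hence there is an index $j$ such that no component of $\Gamma'$ lies in $H_j$. By the semicontinuity of $\dim(\Gamma'\cap H_j)$, the same holds at all points of a dense open subset $U$ of $\Phi$. In particular $L_j$ does not vanish identically on $\Lambda$, so that $\Lambda'=\Lambda\cap\ker L_j$ has dimension $\dim\Lambda-1$. By Lemma \ref{closure}(ii), at all points of $U$ we have $F(\vx)=0$ on $\Gamma\cap H_j$.

Now let $\vy\in S\cap\ker L_j$, and choose a triple $(\Gamma',\Gamma,\vy)\in\Phi$. Since $F(\vx_0)\neq0$, Lemma \ref{limit} yields a component $\Gamma_1$ of $\Gamma$ that passes through $(\vx_0:\vy)$ and lies in $H_j$. Then $(\Gamma',\Gamma_1,\vy)\in\Psi_{\Lambda'}$. We have shown that
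$$S\cap\ker L_j\subset S_{\Lambda'}.$$
As $S\cup\{0\}$ is a cone of dimension $g\geq2$, the left-hand side is non-empty and has dimension at least $g-1$. The induction hypothesis gives $g-1\leq\dim\Lambda-1-k$, as required.
\end{proof}

For $1\leq u\leq n$ let $E_u$ be the union of the sets $Y^\circ$, where $Y$ runs over the small cones of dimension $u$ contained in $X$. It is a constructible set.

\begin{lemma}\label{sweep}
We have $\dim E_u\leq2n-u$.
\end{lemma}
\begin{proof}
For $u=1$ this holds because $\dim X=2n-1$. For $u\geq2$ take $k=u-1$. The fibre of $E_u$ over $\vx_0$ is contained in $\{\vy\in S_{\IC^n};\ F(\vy)=F(\vx_0)\}$. By Lemma \ref{induction} we have $\dim S_{\IC^n}\leq n-u+1$. Since $F(\vx_0)\neq0$, the equation $F(\vy)=F(\vx_0)$ does not hold identically on any component of $S_{\IC^n}$. So every fibre has dimension at most $n-u$.
\end{proof}

\section{Proof of Theorem \ref{paucity}}
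For $P\in X^\circ$ let $u(P)$ be the largest dimension of a small cone in $X$ through $P$. The line through $P$ and the origin is such a cone, and Lemma \ref{degree} gives $u(P)\leq n$.

Let $Y\subset X$ be any variety through $P$ of dimension $k>u(P)$. We claim that
\begin{equation}\label{large}
\deg Y\geq\kappa^{-k}.
\end{equation}
For $k>n$ this follows from Lemma \ref{degree} and the definition of $\kappa$. Suppose that $k\leq n$. The Zariski closure of $\IC Y$ is a cone in $X$ through $P$ of dimension at least $k$, so it is not small. It arises from $Y$ by projection from the origin, so its degree is at most $\deg Y$. Using (\ref{hyp}) we find
$$\deg Y\geq\frac{d}{2m}\geq\frac{1}{2\kappa^{n+1}}>\kappa^{-n}\geq\kappa^{-k},$$
and (\ref{large}) is proved.

Let $1\leq u\leq n-1$. By (\ref{large}) and Lemma \ref{sweep}, we can apply Proposition \ref{count} to the closure of $E_u$, with $r=2n-u$. It shows that the number of integer points $P\in X^\circ$ with $|P|\leq B$ and $u(P)=u$ is $O(B^{u+2(n-u)\kappa+\eps})$. Since $\kappa<1/2$, we have
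$$u+2(n-u)\kappa=n-(n-u)(1-2\kappa)\leq n-1+2\kappa.$$

It remains to treat the points with $u(P)=n$. By Lemma \ref{sweep}, every small cone of dimension $n$ in $X$ is a component of the closure of $E_n$. So there are only finitely many such cones. The graphs of the elements of $\Aut F$ are among them, and therefore $\Aut F$ is finite. Conversely, suppose that one of these cones is a linear space defined over $\IQ$. By Lemma \ref{closure}(i) it contains no non-zero point with $\vx=0$ or $\vy=0$. Hence it is the graph of some $A\in\GL_n(\IQ)$, and $A\in\Aut F$ because the graph lies in $X$. The points on these graphs are excluded from the count. By Lemma \ref{dimgrowth}, each of the other cones contributes $O(B^{n-1+\eps})$ points. This proves Theorem \ref{paucity}.

\section{Truncating the counting domain}\label{trunc}
The region $|F(\vx)|\leq Z$ is unbounded in general, so we have to cut it down to a box before Theorem \ref{paucity} can be used. From now on implied constants may depend on $F$ and $\eps$. Put
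$$\mu=m/d,\qquad B=Z^{1/d},\qquad B_1=B^{1+\mu(1-2\kappa)}.$$
From the definition of $\delta$ we get
\begin{equation}\label{B1}
B_1^n(B/B_1)^{1/\mu}=B^{n-\delta}\qquad\text{and}\qquad B_1^{\,n-1+2\kappa}\leq B^{n-\delta}.
\end{equation}
Moreover $\mu\leq\kappa^{n+1}\leq2^{-n}\kappa$, so that $n\mu\leq1/4$ and $n(n-1)\mu\leq3\kappa/4$. Hence
\begin{equation}\label{far}
\frac{n-1}{1-n\mu}\leq n-1+\kappa\leq n-\delta.
\end{equation}

\begin{lemma}\label{tail}
The set of $\vx\in\IR^n$ with $0<|F(\vx)|\leq Z$ and $|\vx|>B_1$ has volume $O(B^{n-\delta})$, and it contains $O(B^{n-\delta+\eps})$ integer points. In particular $V_F$ is finite.
\end{lemma}
\begin{proof}
No $m+1$ of the $L_i$ have a common non-trivial zero. So for every $\vx$ at least $d-m$ of them satisfy $|L_i(\vx)|\gg|\vx|$. Suppose that $|F(\vx)|\leq B^d$ and $R<|\vx|\leq2R$, where $R\geq1$. Then the product of the other $m$ factors is $O(B^dR^{m-d})$, and one of them satisfies
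$$|L_i(\vx)|\ll R(B/R)^{1/\mu}.$$
Thus these $\vx$ lie in $d$ slabs of width $O(R(B/R)^{1/\mu})$. They form a set of volume $O(R^n(B/R)^{1/\mu})$ that contains $O(R^{n-1}+R^n(B/R)^{1/\mu})$ integer points. We sum over $R=2^lB_1$ with $l\geq0$. As $1/\mu>n$, the terms $R^n(B/R)^{1/\mu}$ add up to $O(B^{n-\delta})$ by (\ref{B1}). This proves the volume bound.

If $\vx$ is an integer point with $F(\vx)\neq0$, then Lemma \ref{schmidt}, applied to the $m$ remaining factors, gives $|F(\vx)|\gg|\vx|^{d-mn-\eps}$. So for integer points only the values $R\ll B^{1/(1-n\mu)+\eps}$ occur. By (\ref{far}) the terms $R^{n-1}$ then add up to $O(B^{n-\delta+\eps})$, after adjusting $\eps$.
\end{proof}

\section{Proof of Theorem \ref{main}}
Let $\cN$ be the set of $\vx\in\IZ^n$ with $|\vx|\leq B_1$ and $0<|F(\vx)|\leq Z$. For $\vx\in\cN$ let $r(\vx)$ be the number of $\vy\in\cN$ with $F(\vy)=F(\vx)$. By Lemma \ref{tail},
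$$R_F(Z)=\sum_{\vx\in\cN}\frac{1}{r(\vx)}+O(B^{n-\delta+\eps}).$$
We have $r(\vx)=\nu(\vx)$ unless one of the following holds:
\begin{itemize}
\item[(a)] $F(\vy)=F(\vx)$ for some $\vy\in\cN$ outside the orbit of $\vx$ under $\Aut F$;
\item[(b)] $A\vx\in\IZ^n$ and $|A\vx|>B_1$ for some $A\in\Aut F$;
\item[(c)] $A\vx=\vx$ for some $A\in\Aut F$ other than the identity.
\end{itemize}
Each case accounts for $O(B^{n-\delta+\eps})$ points of $\cN$. For (a) this follows from Theorem \ref{paucity} and (\ref{B1}), for (b) from Lemma \ref{tail}, and for (c) from (\ref{trivial}) and (\ref{B1}). Therefore
\begin{equation}\label{weighted}
R_F(Z)=\sum_{\vx\in\cN}\frac{1}{\nu(\vx)}+O(B^{n-\delta+\eps}).
\end{equation}

Let $Q$ be a common denominator of the entries of the matrices in $\Aut F$. Then $\nu$ is constant on each class modulo $Q$. By Davenport's lemma \cite{Davenport}, the number of integer points in a compact semialgebraic subset of a cube of side $O(B_1)$ differs from its volume by $O(B_1^{n-1})$, with a constant that is uniform when the number and the degrees of the defining polynomials are bounded. We apply this to each class modulo $Q$ and to the set where $|\vx|\leq B_1$ and $|F(\vx)|\leq Z$. By Lemma \ref{tail} this set has volume $V_FB^n+O(B^{n-\delta})$, and it contains $O(B_1^{n-1})$ integer zeros of $F$. So each class contains $Q^{-n}V_FB^n+O(B^{n-\delta})$ points of $\cN$. Inserting this into (\ref{weighted}) gives
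$$R_F(Z)=W_FV_FB^n+O(B^{n-\delta+\eps}),$$
which is the asymptotic formula.

Finally, suppose that an integer counted by $R_F(Z)$ has representations in two different orbits. Then either one of them is counted in Lemma \ref{tail}, or both lie in $\cN$ and satisfy (a). This gives the second assertion of Theorem \ref{main}.

\section{Proofs of Corollaries \ref{corgp} and \ref{corprim}}

\begin{proof}[Proof of Corollary \ref{corgp}]
General position gives $m_f=n-f$. Put $\kappa_0=d^{-1/(2n-1)}$, so that $\kappa_0<1/2$. As $n-f\leq2^{n-1-f}$, we have
$$m_f/d=(n-f)\kappa_0^{n-1-f}\kappa_0^{n+f}\leq\kappa_0^{n+f},$$
with equality for $f=n-1$. Hence $\kappa=\kappa_0$.

The factors of (\ref{powerform}) are the conjugates $L^\sigma$ of $L=x_1+\theta x_2+\cdots+\theta^{n-1}x_n$. They are in general position by Vandermonde's determinant. Suppose that $K$ has no non-trivial automorphism, and let $A\in\Aut F$. Then $L\circ A$ has coefficients in $K$ and is proportional to some $L^\sigma$. So $\sigma(\theta)\in K$, and $\sigma$ is the identity. Conjugating, we see that every $L^\sigma$ is an eigenvector for composition with $A$. A linear map with $n+1$ eigenvectors in general position is scalar. Thus $A$ is multiplication by a rational $d$-th root of unity, and the values of $W_F$ follow.
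\end{proof}

\begin{proof}[Proof of Corollary \ref{corprim}]
Let $K'$ be the normal closure of $K$, and let $G$ be its Galois group. By hypothesis, $G$ acts faithfully and primitively on the $d$ embeddings $\sigma:K\to K'$. The vectors $p_\sigma=(\sigma\omega_1,\ldots,\sigma\omega_n)$ span $K'^n$. No two of them are proportional, because $\omega_2/\omega_1$ generates $K$. Let $\pi_j$ be the largest proportion of these vectors that lies in a $j$-dimensional subspace of $K'^n$. Then $\pi_1=1/d$ and $\pi_{n-1}=m/d$. Since $m_f\leq m$ for all $f$, it suffices to show that $\pi_{n-1}\to0$ as $d\to\infty$, uniformly in $K$ and in the $\omega_i$.

Let $2\leq j\leq n-1$, let $U$ be a subspace that realises $\pi_j$, and put $t=\lceil2/\pi_j\rceil$. Suppose first that $U$ has at least $t$ distinct conjugates under $G$. Any two of them meet in dimension less than $j$, so inclusion and exclusion gives
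$$1\geq t\pi_j-\binom t2\pi_{j-1}\geq2-\binom t2\pi_{j-1}.$$
Hence $\binom t2\geq1/\pi_{j-1}$. Now suppose that $U$ has fewer than $t$ conjugates. The kernel of the action of $G$ on these conjugates is a normal subgroup of index at most $t!$. It preserves the non-empty proper set of embeddings $\{\sigma;\ p_\sigma\in U\}$, so it is intransitive. An intransitive normal subgroup of a primitive permutation group is trivial, and therefore $t!\geq|G|\geq d$.

In both cases $t\to\infty$ when $d\to\infty$ and $\pi_{j-1}\to0$. By induction on $j$ we conclude that $\pi_{n-1}\to0$.
\end{proof}

\end{document}
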